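# Positivity of Kostka–Foulkes polynomials and regularization of intertwiners for symmetrizable Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Broer's vanishing theorem for the cotangent bundle of the flag variety, in its Lie algebra form, to every symmetrizable Kac–Moody algebra. It follows that the Kostka–Foulkes polynomial $K_{\Lambda\mu}(q)$ has nonnegative coefficients for every dominant weight $\mu$ of an integrable highest weight module $L(\Lambda)$. This was known in finite and affine type. From the vanishing theorem we deduce the conjecture of Styrkas, Tarasov and Varchenko on regularizing operators, for all simple Lie algebras and for all symmetrizable Kac–Moody algebras. We also prove their second conjecture and its quantum version, which is due to Berenstein, Greenstein and Li.

## 1. Introduction

Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n$ be a complex symmetrizable Kac–Moody algebra, and put $\mathfrak b=\mathfrak h\oplus\mathfrak n$. We use the standard notation $e_i,h_i,f_i,\alpha_i,\Delta^+,Q^+,W,\rho$, and write $w\cdot\lambda=w(\lambda+\rho)-\rho$. The invariant form satisfies $(\alpha_i,\alpha_i)>0$. Throughout, $\Lambda$ is dominant integral and $L=L(\Lambda)$ is the integrable module of highest weight $\Lambda$.

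Let $M_\lambda$ be the Verma module. For $u\in L[\mu]$ and generic $\lambda$ there is a unique intertwiner
$$\Phi^u_\lambda:M_{\lambda+\mu}\to M_\lambda\otimes L,\qquad 1_{\lambda+\mu}\mapsto 1_\lambda\otimes u+\text{lower terms}.$$
It is rational in $\lambda$. Styrkas, Tarasov and Varchenko [STV] asked whether one polynomial change of basis can both remove its poles and trivialize the dynamical Weyl group.

For every $\lambda$, the associated graded $\mathfrak n$-module of $M_\lambda$ under the PBW filtration is
$$S=\bigoplus_{k\ge0}S^k,\qquad S^k=\operatorname{Sym}^k(\mathfrak g/\mathfrak b).$$
We answer their question by determining the $\mathfrak n$-cohomology of $S\otimes L$ at dominant weights of $L$. Its graded Euler characteristic is Lusztig's $q$-analogue of weight multiplicity, the Kostka–Foulkes polynomial
$$K_{\Lambda\mu}(q)=\sum_{w\in W}(-1)^{\ell(w)}\mathcal P(w\cdot\Lambda-\mu;q),\qquad \sum_\beta \mathcal P(\beta;q)e^{-\beta}=\prod_{\alpha>0}(1-qe^{-\alpha})^{-\operatorname{mult}\alpha}.$$

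### Previous results

In finite type, positivity of $K_{\Lambda\mu}$ follows from work of Lusztig [Lu] and Kato [Kat]. Brylinski [Bry] and Broer [Bro] explained it by a filtration and a vanishing theorem.

Viswanath [Vi] developed these polynomials for all symmetrizable $\mathfrak g$ and obtained partial positivity results in affine type. Slofstra [Sl] proved vanishing and positivity in affine type. For indefinite $\mathfrak g$ his theorem requires the components of the support of $\Lambda-\mu$ to be of finite or affine type. To my knowledge this is the best previous result. The recent Kac–Moody geometric Satake equivalence [BV] is also proved in affine type.

Regularizing operators were constructed in [STV] for $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$, and conjectured to exist for every simple Lie algebra. In finite type, Ginzburg and Riche [GR] later proved the closely related facts that universal intertwiners form free modules and carry Weyl group symmetries.

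### Vanishing and positivity

**Theorem A.** *Let $\mathfrak g$ be any symmetrizable Kac–Moody algebra and let $\mu$ be a dominant weight of $L$. Then*
$$H^p(\mathfrak n,S\otimes L)[\mu]=0\qquad\text{for all }p>0.$$

Let $\mathsf d$ act on $L[\mu+\beta]$, for $\beta\in Q^+$, by the height of $\beta$. Put
$$L[\mu]_{\le k}=\{u\in L[\mu]:(\mathsf d^{-1}x)^{k+1}u=0\text{ for all }x\in\mathfrak n\}.$$
This is an explicit form of a filtration introduced in [Sl, §3]. It is shown there to be the Brylinski–Kostant filtration in finite type and the principal Heisenberg filtration in affine type.

**Theorem B.** *Let $\mu\le\Lambda$ be dominant. Then $K_{\Lambda\mu}(q)$ has nonnegative coefficients if and only if $\mu$ is a weight of $L$. In that case*
$$K_{\Lambda\mu}(q)=\sum_k q^k\dim\big(L[\mu]_{\le k}/L[\mu]_{\le k-1}\big).$$

### Regularizing operators

Suppose $v\in L$ satisfies $e_iv=0$ and $h_iv=nv$. Put $t=\lambda(h_i)$. Following [STV, §4], define
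$$\bar s_i\,f_i^kv=f_i^{n-k}v,\qquad A_{s_i}(\lambda)f_i^kv=(-1)^n\binom{-t-2}{n-k}\binom tk^{-1}f_i^{n-k}v.\tag{1}$$
These operators extend to a cocycle, $A_{ww'}(\lambda)=A_w(w'\cdot\lambda)A_{w'}(\lambda)$, called the dynamical Weyl group. This is [STV, Theorem 5] in finite type. The general case follows because each Coxeter relation involves a finite-dimensional subalgebra of rank at most two. The operators $\bar w=A_w(-\rho)$ form a representation of $W$ generated by the $\bar s_i$.

For a real root $\alpha$, let
$$d_\mu(\alpha,k)=\min(\dim L[\mu],\dim L[\mu+k\alpha]).$$
This is the number of $\mathfrak{sl}_2(\alpha)$-strings through both weights. For imaginary $\alpha$, let $d_\mu(\alpha,k)=\operatorname{mult}\alpha\cdot\dim L[\mu+k\alpha]$. For a weight $\mu$ of $L$, put
$$\mathcal D_\mu(\lambda)=\prod_{\alpha>0}\prod_{k\ge1}\chi_{\alpha,k}(\lambda)^{d_\mu(\alpha,k)},\qquad \chi_{\alpha,k}(\lambda)=2(\lambda+\rho,\alpha)-k(\alpha,\alpha).$$
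We write $\doteq$ for equality up to a nonzero constant.

A *regularizing operator* is a family $N=\bigoplus_\mu N_\mu$ of polynomial maps $N_\mu:\mathfrak h^*\to\operatorname{End}L[\mu]$ such that:

- **(R1)** $\widetilde\Phi^u_\lambda:=\Phi_\lambda^{N(\lambda)u}$ is polynomial in $\lambda$;
- **(R2)** $N(w\cdot\lambda)^{-1}A_w(\lambda)N(\lambda)$ is independent of $\lambda$;
- **(R3)** $\det N_\mu\doteq\mathcal D_\mu$.

Condition (R3) corrects [STV, (5.1)], where the exponent is printed as $\dim L[\mu+k\alpha]$ with $k\ge0$. The $\mathfrak{sl}_3$ example there shows that $k\ge1$ is meant, and then the two conditions agree for dominant $\mu$. For other weights the minimum is necessary. In the adjoint module of $\mathfrak{sl}_3$, with highest root $\theta$, constancy of $N_\theta$ and (R2) force $\deg N_{-\theta}=4$, while the printed exponents give $5$. In finite type $\mathcal D_\mu$ is the denominator of $\det A_{w_0}|_{L[\mu]}$, by (12) below. So (R3) is the minimality condition described in [STV, Lemma 6].

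**Theorem C.** *For every symmetrizable $\mathfrak g$ and every $L=L(\Lambda)$ there is a regularizing operator with the following properties.*

1. *$N(w\cdot\lambda)^{-1}A_w(\lambda)N(\lambda)=\bar w$ for all $w\in W$.*
2. *For every $\lambda\in\mathfrak h^*$, the map $u\mapsto\widetilde\Phi^u_\lambda$ from $L[\mu]$ to $\operatorname{Hom}_{\mathfrak g}(M_{\lambda+\mu},M_\lambda\otimes L)$ is injective. It is bijective if $\mu$ is a dominant weight of $L$.*
3. *For such $\mu$, there is a basis $(u_j)$ of $L[\mu]$ with $\sum_j q^{\deg_\lambda N(\lambda)u_j}=K_{\Lambda\mu}(q)$.*

Taking direct sums proves the main conjecture of [STV].

### Reversing strings

Let $V$ be an integrable module in category $\mathcal O$ over $U_q(\mathfrak g)$, where now $q=1$ or $q$ is not a root of unity. Using divided powers, define involutions of $V$ by
$$\sigma_i f_i^{(k)}v=f_i^{(n-k)}v\qquad(e_iv=0,\ v\text{ of }h_i\text{-weight }n).$$

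**Theorem D.** *The $\sigma_i$ satisfy the braid relations, and so define an action of $W$ on $V$.*

This proves [STV, Conjecture 3] and [BGL, Conjecture 1.2]. The latter paper treats commuting nodes and modules whose nonzero weights have multiplicity one.

### Method

The proof of Theorem A starts from the Laplacian method of Teleman [Te], Fishel–Grojnowski–Teleman [FGT] and Slofstra [Sl]. The identity in §2 is a form of Slofstra's computation, and we include a direct proof.

In indefinite type the Cartan term of this identity can be negative. The new step, in §3, combines it with the term coming from $\mu$. Using only that the weights of $L$ are bounded by $\Lambda$, we write the total as a sum of nonnegative terms.

## 2. The Laplacian

Adding to $\Lambda$ and $\mu$ a functional that vanishes on all $h_i$ does not affect Theorem A. We may therefore take $\Lambda$ real and work over $\mathbb R$ in §§2–3. For $x\in\mathfrak g$, write $x=x_-+x_0+x_+$ for the triangular decomposition, and put $x_{\le0}=x_-+x_0$ and $x_{\ge0}=x_0+x_+$.

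Let $x\mapsto x^t$ be the anti-involution that fixes $\mathfrak h$ and exchanges $e_i$ and $f_i$. By [Kac, Theorem 11.7], the form $(x,x^t)$ is positive definite on $\mathfrak n$, and $L$ has a positive definite inner product for which $x^*=x^t$.

Choose a basis of root vectors $x_a\in\mathfrak g_{\beta_a}$ of $\mathfrak n$ such that $y_a=x_a^t$ satisfies $(x_a,y_b)=\delta_{ab}$. Write $[x_a,x_b]=\sum_c\kappa_{ab}^cx_c$. Let $H_a\in\mathfrak h$ correspond to $\beta_a$ under the form. Invariance gives
$$[y_a,y_b]=-\sum_c\kappa_{ab}^cy_c,\qquad [x_b,y_a]=\sum_m\kappa_{mb}^ay_m+\delta_{ab}H_a+\sum_m\kappa_{ma}^bx_m.\tag{2}$$
In these coordinates, [Kac, Lemma 11.6] states that
$$\sum_{a,b}\kappa_{ab}^c\kappa_{ab}^m=\delta_{cm}(2\rho-\beta_c,\beta_c).\tag{3}$$

Let $(V,\pi)$ be a $\mathfrak b$-module that is a direct sum of finite-dimensional weight spaces, with weights in $\Lambda-Q^+$. Identify $\mathfrak n^-$ with the restricted dual of $\mathfrak n$. The cohomology $H^\bullet(\mathfrak n,V)$ is that of $C(V)=\bigwedge\mathfrak n^-\otimes V$ with differential
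$$d=d_0+\sum_a\varepsilon_a\pi(x_a),\qquad d_0=-\tfrac12\sum_{a,b,c}\kappa_{ab}^c\varepsilon_a\varepsilon_b\iota_c.$$
Here $\varepsilon_a$ is exterior multiplication by $y_a$ and $\iota_a$ is contraction with $x_a$. Each weight space of $C(V)$ is finite-dimensional, and all sums below are finite on any given vector.

Give $V$ an inner product with orthogonal weight spaces. Extend $\pi$ linearly to $\mathfrak g$ by $\pi(y_a)=\pi(x_a)^*$. This need not be a representation, and we define its curvature by
$$R_{ba}=[\pi(x_b),\pi(y_a)]-\pi([x_b,y_a]).$$

Put $r_a=\operatorname{ht}\beta_a$. Give $\bigwedge\mathfrak n^-$ the inner product induced by $\langle y_a,y_b\rangle=\delta_{ab}/r_a$, so that $\varepsilon_a^*=r_a^{-1}\iota_a$.

**Proposition 1.** *Let $\omega\in C(V)[\mu]$ and put $\omega_a=\varepsilon_a^*\omega$. Then*
$$\|d\omega\|^2+\|d^*\omega\|^2\ \ge\ \sum_a(\mu+2\rho,\beta_a)\|\omega_a\|^2+\sum_{a,b}\langle R_{ba}\omega_a,\omega_b\rangle.$$

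*Proof.* For $y\in\mathfrak n^-\oplus\mathfrak h$, let $T(y)$ be the adjoint action on $\bigwedge\mathfrak n^-$. Put $D(y)=T(y)+\pi(y)$ and $D_a=D(y_a)$. Thus $T(y_a)=-\sum_{b,c}\kappa_{ab}^c\varepsilon_c\iota_b$.

If $\kappa_{ab}^c\ne0$, then $r_c=r_a+r_b$, so $r_c/(r_ar_b)=r_a^{-1}+r_b^{-1}$. Taking adjoints therefore gives
$$d^*=\sum_ar_a^{-1}D_a\iota_a,\qquad D_a^*=\pi(x_a)-\sum_{b,c}\frac{r_b}{r_c}\kappa_{ab}^c\varepsilon_b\iota_c.\tag{4}$$
We also have $d\iota_a+\iota_ad=\pi(x_a)-\sum_{b,c}\kappa_{ab}^c\varepsilon_b\iota_c$.

We claim that
$$[d,D_a]=\sum_b\varepsilon_b\big(D([x_b,y_a]_{\le0})+R_{ba}\big).\tag{5}$$
For $y,z\in\mathfrak n^-$ and $x,x'\in\mathfrak n$, the value of the two-form $[d_0,T(y)]z$ at $(x,x')$ is
$$-(z,[[x,x'],y])+(z,[[x,y]_+,x'])+(z,[x,[x',y]_+]).$$
By the Jacobi identity and invariance, this equals
$$([[x,y]_{\le0},z],x')-([[x',y]_{\le0},z],x).$$
Hence $[d_0,T(y)]=\sum_b\varepsilon_bT([x_b,y]_{\le0})$, since both sides are odd derivations that agree on generators. By (2), we also have
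$$\sum_b[\varepsilon_b,T(y_a)]\pi(x_b)=-\sum_b\varepsilon_b\pi([x_b,y_a]_+).$$
The remaining part of $[d,D_a]$ is $\sum_b\varepsilon_b\big(\pi([x_b,y_a])+R_{ba}\big)$. Adding the three parts proves (5).

On $C(V)[\mu]$ we now obtain
$$\begin{aligned}dd^*+d^*d={}&\sum_ar_a^{-1}D_a\Big(\pi(x_a)-\sum_{b,c}\kappa_{ab}^c\varepsilon_b\iota_c\Big)+\sum_{a,b,c}r_c^{-1}\kappa_{ab}^c\varepsilon_bD_a\iota_c\\&+\sum_a(\mu+\beta_a,\beta_a)\varepsilon_a\varepsilon_a^*+\sum_{a,b}\varepsilon_bR_{ba}\varepsilon_a^*.\end{aligned}$$
In the second sum substitute $\varepsilon_bD_a=D_a\varepsilon_b+\sum_m\kappa_{ab}^m\varepsilon_m$. By (3) and (4), the result is
$$dd^*+d^*d=\sum_ar_a^{-1}D_aD_a^*+\sum_a(\mu+2\rho,\beta_a)\varepsilon_a\varepsilon_a^*+\sum_{a,b}\varepsilon_bR_{ba}\varepsilon_a^*.$$
The first sum is positive semidefinite, which proves the proposition. ∎

Now take $V=S\otimes L$. Let $p_a\in S^1$ be the image of $y_a$. Give $S$ the Fock inner product, in which multiplication by $p_a$ has adjoint $\partial_a=\partial/\partial p_a$. This inner product is not rescaled by the $r_a$. Put
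$$P_{ma}=\sum_c\kappa_{mc}^ap_c.$$

**Proposition 2.** *For $\omega\in C(S\otimes L)[\mu]$,*
$$\|d\omega\|^2+\|d^*\omega\|^2\ \ge\ \sum_m\Big\|\sum_aP_{ma}\omega_a\Big\|^2+\mathcal Q(\omega),\tag{6}$$
*where*
$$\mathcal Q(\omega)=\sum_a(\mu,\beta_a)\|\omega_a\|^2+\sum_{a,b}(\beta_a,\beta_b)\langle p_a\omega_a,p_b\omega_b\rangle.$$

*Proof.* Curvature is additive under tensor products, and it vanishes on $L$. On $S$, the operator $\pi(x)$ is, for every $x\in\mathfrak g$, the derivation extending $z\mapsto[x,z]_-$ on $\mathfrak n^-$. So $R_{ba}$ is the derivation extending
$$z\mapsto[y_a,[x_b,z]]_--[y_a,[x_b,z]_-]=[y_a,[x_b,z]_{\ge0}]_-.$$
By (2), this means
$$R_{ba}=(\beta_a,\beta_b)p_ap_b^*+\sum_mP_{ma}P_{mb}^*.$$
Commuting the factors and using (3), we get
$$R_{ba}+\delta_{ab}(2\rho,\beta_a)=(\beta_a,\beta_b)p_b^*p_a+\sum_mP_{mb}^*P_{ma}.$$
Substitute this in Proposition 1. ∎

## 3. Proof of Theorem A

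Let $\mu$ be a dominant weight of $L$. Write
$$\Lambda-\mu=\sum_in_i\alpha_i,\qquad\Sigma=\{i:n_i>0\},\qquad J=\{i\in\Sigma:\mu(h_i)=0\}.$$

**Lemma 3.** *For vectors $\tau_i$ ($i\in\Sigma$) in a Euclidean space, put*
$$\mathcal B(\tau)=\sum_in_i(\mu,\alpha_i)\|\tau_i\|^2+\sum_{i,j}n_in_j(\alpha_i,\alpha_j)\langle\tau_i,\tau_j\rangle.$$
*Then $\mathcal B$ is positive definite. Consequently $J$ is of finite type.*

*Proof.* Expanding the squares shows that
$$\mathcal B(\tau)=\sum_in_i(\Lambda,\alpha_i)\|\tau_i\|^2+\sum_{i<j}n_in_j|(\alpha_i,\alpha_j)|\,\|\tau_i-\tau_j\|^2.\tag{7}$$
Thus $\mathcal B\ge0$. If $\mathcal B(\tau)=0$, then $\tau$ is constant on each connected component of $\Sigma$ and vanishes wherever $\Lambda(h_i)>0$.

Every component contains such a node. Indeed, choose a nonzero vector $f_{i_1}\cdots f_{i_s}v_\Lambda$ of weight $\mu$. The rightmost factor $f_i$ belonging to a given component commutes with all factors to its right, so $f_iv_\Lambda\ne0$. Hence $\tau=0$.

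For real numbers $\tau_i$ supported on $J$, we have $\mathcal B(\tau)=(\gamma,\gamma)$ with $\gamma=\sum n_i\tau_i\alpha_i$. So the symmetrized Cartan matrix of $J$ is positive definite. ∎

Let $\omega\in C(S\otimes L)[\mu]$. The vector $\omega_a$ has weight $\mu+\beta_a$, so it vanishes unless $\beta_a$ is supported in $\Sigma$. Write $\beta_a=\sum_i\ell_{ai}\alpha_i$. For $i\in\Sigma$ put
$$\nu_i=\sum_a\ell_{ai}\|\omega_a\|^2,\qquad\tau_i=\frac1{n_i}\sum_a\ell_{ai}\,p_a\omega_a.$$
Each $\tau_i$ has weight $\mu$. Directly from the definitions,
$$\mathcal Q(\omega)=\mathcal B(\tau)+\sum_{i\in\Sigma}(\mu,\alpha_i)\big(\nu_i-n_i\|\tau_i\|^2\big).\tag{8}$$

**Lemma 4.** *We have $n_i\|\tau_i\|^2\le\nu_i$.*

*Proof.* The self-adjoint operator $\sum_a\ell_{ai}p_a\partial_a$ multiplies a monomial $p_{a_1}\cdots p_{a_k}$ by the coefficient of $\alpha_i$ in $\beta_{a_1}+\dots+\beta_{a_k}$. All weights of $\bigwedge\mathfrak n^-\otimes L$ are at most $\Lambda$. So the eigenvalues of this operator on $C(S\otimes L)[\mu]$ are at most $n_i$. By the Cauchy–Schwarz inequality,
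$$n_i\|\tau_i\|^2=\sum_a\ell_{ai}\langle\omega_a,\partial_a\tau_i\rangle\le\nu_i^{1/2}\Big(\sum_a\ell_{ai}\|\partial_a\tau_i\|^2\Big)^{1/2}\le\nu_i^{1/2}n_i^{1/2}\|\tau_i\|.\qquad∎$$

*Proof of Theorem A.* The complex $C(S\otimes L)[\mu]$ is finite-dimensional, so every cohomology class has a representative $\omega$ with $d\omega=d^*\omega=0$.

By Lemmas 3 and 4 and dominance of $\mu$, every term on the right of (8) is nonnegative. By (6), all these terms vanish, as do the squares in (6). Thus
$$\tau_i=0\ \ (i\in\Sigma),\qquad\nu_i=0\ \ (i\in\Sigma\setminus J),\qquad\sum_aP_{ma}\omega_a=0\ \ (\text{all }m).$$
The second condition shows that $\omega_a=0$ unless $\beta_a$ lies in the finite set $\Delta_J^+$ of positive roots supported in $J$. The remaining $\omega_a$ satisfy
$$\sum_a\ell_{ai}p_a\omega_a=0\ \ (i\in J),\qquad\sum_aP_{ma}\omega_a=0\ \ (\beta_m\in\Delta_J^+).\tag{9}$$

This is a linear system over the domain $S$, with unknowns in the free $S$-module $C(S\otimes L)$. Let $\mathfrak g_J$ be the semisimple subalgebra attached to $J$, with Borel subalgebra $\mathfrak b_J$ and nilradical $\mathfrak n_J\subset\mathfrak b_J$. Specialize the $p_c$ to the coordinates of a point $X\in\mathfrak n_J$. The coefficients of (9) become the matrix entries of
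$$\mathfrak b_J\to\mathfrak n_J,\qquad z\mapsto[z,X],$$
where $z$ runs through the fundamental coweights and the $x_m$.

For $X=\sum_{i\in J}e_i$ this map is onto, by the representation theory of the principal $\mathfrak{sl}_2$. So some maximal minor of (9) is a nonzero polynomial, and all $\omega_a$ vanish. A cochain killed by every contraction has exterior degree zero. ∎

## 4. Proof of Theorem B

By the Weyl–Kac formula,
$$\sum_\mu K_{\Lambda\mu}(q)e^\mu=\operatorname{ch}L\cdot\prod_{\alpha>0}\Big(\frac{1-e^{-\alpha}}{1-qe^{-\alpha}}\Big)^{\operatorname{mult}\alpha}.\tag{10}$$
Hence $K_{\Lambda\mu}(1)=\dim L[\mu]$. For $\mu\le\Lambda$, the defining sum shows that $K_{\Lambda\mu}$ is monic of degree $\operatorname{ht}(\Lambda-\mu)$. If $\mu$ is not a weight, it must therefore have a negative coefficient.

Now let $\mu$ be a dominant weight of $L$, and put $I_k=(S^k\otimes L)^{\mathfrak n}[\mu]$. The right side of (10) is the graded Euler characteristic of $C(S\otimes L)$. Theorem A gives
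$$K_{\Lambda\mu}(q)=\sum_kq^k\dim I_k,\tag{11}$$
which proves positivity.

To identify the filtration, regard elements of $S\otimes L$ as polynomial maps $F:\mathfrak n\to L$. Invariance under $z\in\mathfrak n$ means $\partial_{[z,x]}F(x)=zF(x)$. For $u\in L[\mu]$, the vector
$$F_u(x)=\sum_{k\ge0}(\mathsf d^{-1}x)^ku$$
is the unique element of $u+\bigoplus_{\beta>0}L[\mu+\beta]$ killed by $\mathsf d-x$. Conjugating $\mathsf d-x$ by $\exp(sz)$ and differentiating at $s=0$ gives
$$\partial_{[z,x]+[\mathsf d,z]}F_u(x)=zF_u(x).$$
Differentiation in the constant direction $[\mathsf d,z]\in\mathfrak n$ lowers the degree. So the top homogeneous part of $F_u$ is invariant.

Taking the part of degree $k$ therefore gives injections $L[\mu]_{\le k}/L[\mu]_{\le k-1}\to I_k$. Summed over $k$, both sides have dimension $\dim L[\mu]$, by (11). Hence all these maps are isomorphisms. ∎

## 5. Proof of Theorem C

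Let $\mathcal R=\mathbb C[\mathfrak h^*]$. Consider the universal Verma module
$$\mathbf M=U(\mathfrak g)/U(\mathfrak g)\mathfrak n=U(\mathfrak n^-)\otimes\mathcal R,$$
graded by $-Q^+$. The $\mathcal R$-module
$$\mathcal H_\mu=(\mathbf M\otimes L)^{\mathfrak n}[\mu]$$
consists of the polynomial families of singular vectors $\phi(\lambda)\in(M_\lambda\otimes L)[\lambda+\mu]$. Let $\langle\phi\rangle\in\mathcal R\otimes L[\mu]$ be the coefficient of $1_\lambda$. For generic $\lambda$ a singular vector is determined by this coefficient, so $\phi\mapsto\langle\phi\rangle$ is injective.

### 5.1. A basis for dominant weights

Let $F_k=U_{\le k}(\mathfrak n^-)\otimes\mathcal R$. Let $G_k\subset F_k$ be the image of $U_{\le k}(\mathfrak g)$ in $\mathbf M$. Thus $G_k$ consists of the elements of total degree at most $k$ in $\mathfrak n^-$ and $\lambda$. Both subspaces are $\mathfrak n$-stable. As $\mathfrak n$-modules,
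$$F_k/F_{k-1}=S^k\otimes\mathcal R,\qquad(G_k\cap F_j)/(G_k\cap F_{j-1})=S^j\otimes\mathcal R_{\le k-j},$$
with trivial action on $\mathcal R$.

In particular, the symbol map $G_k\to S^k$ is onto, and its kernel has a finite filtration by copies of the $S^j$. Let $\mu$ be a dominant weight of $L$. By Theorem A in degree one, each $v\in I_k$ has a *lift*, by which we mean an element of $\mathcal H_\mu\cap(G_k\otimes L)$ with symbol $v$.

Choose a homogeneous basis $v_j\in I_{k_j}$ of $\bigoplus_kI_k$. By (11) it has $\dim L[\mu]$ elements.

**Lemma 5.** *Any lifts $\phi_j$ of the $v_j$ form an $\mathcal R$-basis of $\mathcal H_\mu$. For every $\lambda$, the vectors $\phi_j(\lambda)$ form a basis of the singular vectors of weight $\lambda+\mu$ in $M_\lambda\otimes L$. Moreover, $\det(\langle\phi_j\rangle)_j\doteq\mathcal D_\mu$.*

*Proof.* The symbol of an invariant element of $F_k\otimes L$ of weight $\mu$ lies in $I_k\otimes\mathcal R$. Subtracting a combination of the $\phi_j$ and inducting on $k$ shows that the $\phi_j$ span $\mathcal H_\mu$. They are independent because their symbols are. The same argument applies to the PBW filtration of $M_\lambda$, whose quotients are the $S^k$ for every $\lambda$.

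For the determinant, let $\mathbf M^\vee=\bigoplus_\beta\operatorname{Hom}(U(\mathfrak n)[\beta],\mathcal R)$, with $\mathfrak n$-action $(x\xi)(g)=\xi(gx)$. The Shapovalov map $\mathbf M\to\mathbf M^\vee$ sends $v$ to the functional whose value at $g$ is the weight-zero component of $gv$. It is a map of $\mathfrak n$-modules. By the Kac–Kazhdan formula [KK, Theorem 1], its determinant in weight $-\beta$ is
$$\operatorname{Sh}_\beta\doteq\prod_{\alpha>0}\prod_{k\ge1}\chi_{\alpha,k}^{\operatorname{mult}\alpha\cdot\mathcal P(\beta-k\alpha;1)}.$$

It induces a map
$$C(\mathbf M\otimes L)[\mu]\to C(\mathbf M^\vee\otimes L)[\mu]$$
of bounded complexes of finite free $\mathcal R$-modules, which is an isomorphism over the fraction field. The first complex is exact in positive degrees by Theorem A and the filtration $F_\bullet$. So is the second, because it is obtained by dualizing the free $U(\mathfrak n)$-module $U(\mathfrak n)\otimes L^*$. Evaluation at $g=1$ identifies its $H^0$ with $\mathcal R\otimes L[\mu]$. The induced map on $H^0$ is $\phi\mapsto\langle\phi\rangle$.

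Augment both complexes by their $H^0$. They become exact, and so split over every local ring of $\mathcal R$. The alternating product of the determinants of the map is thus a unit at every point, and hence a constant. Therefore
$$\det(\langle\phi_j\rangle)_j\doteq\prod_\beta\operatorname{Sh}_\beta^{c_\beta},\qquad c_\beta=\sum_p(-1)^p\dim\big({\textstyle\bigwedge^p}\mathfrak n^-\otimes L\big)[\mu+\beta].$$
The alternating character of $\bigwedge\mathfrak n^-$ is inverse to the character of $U(\mathfrak n^-)$. Hence
$$\sum_\beta c_\beta\,\mathcal P(\beta-k\alpha;1)=\dim L[\mu+k\alpha].$$
Since $\mu$ is dominant, $\dim L[\mu+k\alpha]\le\dim L[\mu]$ for real $\alpha>0$. So the product is $\mathcal D_\mu$. ∎

### 5.2. The Weyl group action

The next lemma uses powers of $f_i$ with a variable exponent, in the spirit of [STV, Appendix A].

**Lemma 6.** *There is an action $w\mapsto\mathsf A_w$ of $W$ on $\bigoplus_\mu\mathcal H_\mu$, with $\mathsf A_w\mathcal H_\mu=\mathcal H_{w\mu}$, such that:*

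(a) *$\langle\mathsf A_w\phi\rangle(w\cdot\lambda)=A_w(\lambda)\langle\phi\rangle(\lambda)$ as rational functions;*

(b) *for every $\lambda$, $(\mathsf A_w\phi)(w\cdot\lambda)=0$ if and only if $\phi(\lambda)=0$;*

(c) *if $\mu$ is dominant and $\mu(h_i)=0$, then $\mathsf A_{s_i}$ takes lifts of $v\in I_k$ to lifts of $v$.*

*Proof.* Fix $i$, and put $f=f_i$, $t=\lambda(h_i)$ and $m=\mu(h_i)$. Let $\mathfrak m$ be the sum of the negative root spaces other than $\mathbb Cf$. With the adjoint action on $U(\mathfrak m)$, the space $E=U(\mathfrak m)\otimes L$ is a locally finite $\mathfrak{sl}_2(\alpha_i)$-module. Let $M(t)$ be the Verma module for $\mathfrak{sl}_2$. PBW gives an $\mathfrak{sl}_2$-isomorphism
$$M_\lambda\otimes L\cong M(t)\otimes E,\qquad gf^j1_\lambda\otimes u\longleftrightarrow f^j1_t\otimes(g\otimes u).$$

For $\phi\in\mathcal H_\mu$, write $\phi(\lambda)=\sum_jf^j1_t\otimes\phi^{(j)}(\lambda)$, with $\phi^{(j)}=0$ for $j<0$. For $l\in\mathbb Z$ put
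$$\psi^{(l)}(\lambda)=\sum_{r\ge0}\binom{t+m+1}{r}f^r\phi^{(l+r-m)}(\lambda).$$
These are polynomials in $\lambda$. Only finitely many are nonzero, because $E$ is locally finite.

Suppose $t$ is a large integer. Then
$$f^{t+m+1}\phi(\lambda)=\sum_lf^{t+1+l}1_t\otimes\psi^{(l)}(\lambda)$$
is killed by $\mathfrak n$. If $l$ is least with $\psi^{(l)}(\lambda)\ne0$, then $e_if^{t+1+l}1_t=0$, which forces $l=0$. So this vector lies in $M_{s_i\cdot\lambda}\otimes L$, where $1_{s_i\cdot\lambda}=f^{t+1}1_\lambda$.

Such $\lambda$ are Zariski dense. Hence the formula
$$(\mathsf A_{s_i}\phi)(s_i\cdot\lambda)=\sum_{l\ge0}f^l1_{-t-2}\otimes\psi^{(l)}(\lambda)$$
defines an element of $\mathcal H_{s_i\mu}$.

The counit of $U(\mathfrak m)$ gives an $\mathfrak{sl}_2$-map $E\to L$. Applying it reduces the computation of the leading coefficient to $\mathfrak{sl}_2$. There, $A_{s_i}(\lambda)$ is by definition the effect of $f^{t+m+1}$ on leading coefficients [STV, (4.4)–(4.5)]. This proves (a) for $s_i$. The cocycle property and the injectivity of $\phi\mapsto\langle\phi\rangle$ then give the $W$-action and (a) in general.

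The formula shows that $\phi(\lambda)=0$ implies $(\mathsf A_{s_i}\phi)(s_i\cdot\lambda)=0$. Since $\mathsf A_{s_i}^2=1$, this gives (b).

Finally, let $m=0$. The adjoint action of $f$ preserves the PBW filtration of $U(\mathfrak m)$. So the term with index $r$ lowers the degree in $\mathfrak n^-$ by at least $r$ and raises the degree in $\lambda$ by at most $r$. The term with $r=0$ is $\phi$ itself, up to an affine change of $\lambda$. Thus membership in $G_k\otimes L$ and the symbol are both preserved, which proves (c). ∎

**Lemma 7.** *For a dominant weight $\mu$ of $L$, the lifts $\phi_j$ can be chosen invariant under the stabilizer $W_\mu$.*

*Proof.* Use the sets $\Sigma$ and $J$ of §3. Only roots supported in $\Sigma$ occur in the first factor of $(U(\mathfrak n^-)\otimes L)[\mu]$. So the equations defining $\mathcal H_\mu$ involve only the coordinates $\lambda(h_i)$ with $i\in\Sigma$. Complete these to a linear coordinate system and set the other coordinates to zero. This gives lifts that depend only on the $\lambda(h_i)$, $i\in\Sigma$.

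The group $W_J$ preserves this property, and it is finite by Lemma 3. By Lemma 6(c), averaging gives $W_J$-invariant lifts with this property.

The group $W_\mu$ is generated by the $s_i$ with $\mu(h_i)=0$ [Kac, Proposition 3.12]. Suppose such an $i$ lies outside $\Sigma$. Then
$$0=\mu(h_i)=\Lambda(h_i)+\sum_{j\in\Sigma}n_j|\alpha_j(h_i)|,$$
so $i$ is not joined to $\Sigma$. Hence $\lambda\mapsto s_i\cdot\lambda$ fixes our coordinates. Also $f_i$ does not occur in the first factor of our lifts. The formula for $\mathsf A_{s_i}$ now shows that it fixes them. ∎

### 5.3. Construction of $N$

For each dominant weight $\mu$ of $L$, choose invariant lifts $\phi_j$ and a basis $(u_j)$ of $L[\mu]$. Define a linear map $\Psi:L\to\bigoplus_\mu\mathcal H_\mu$ by
$$\Psi(\bar wu_j)=\mathsf A_w\phi_j.$$
This is well defined. Indeed, every weight of $L$ is conjugate to a unique dominant weight $\mu$. The group $W_\mu$ fixes the $\phi_j$, and it acts trivially on $L[\mu]$ by (1).

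Put $N(\lambda)u=\langle\Psi u\rangle(\lambda)$. Then $\widetilde\Phi^u_\lambda$ is the intertwiner given by the singular vector $(\Psi u)(\lambda)$, so (R1) holds. Since $\Psi\bar w=\mathsf A_w\Psi$, Lemma 6(a) gives
$$A_w(\lambda)N(\lambda)=N(w\cdot\lambda)\bar w.$$
Part 2 of the theorem follows from Lemma 5 and Lemma 6(b).

Condition (R3) holds for dominant weights by Lemma 5. It extends to all weights once we show that
$$\det\big(\bar s_iA_{s_i}(\lambda)|_{L[\mu]}\big)\doteq\frac{\mathcal D_{s_i\mu}(s_i\cdot\lambda)}{\mathcal D_\mu(\lambda)}.\tag{12}$$
The factors with $\alpha\ne\alpha_i$ cancel on the right, because $s_i$ permutes these roots. On the left, use (1) and $\binom tk\doteq\prod_{j=1}^k\chi_{\alpha_i,j}(\lambda)$. The factor $\chi_{\alpha_i,j}(\lambda)$ occurs in the denominator once for each string through $\mu$ and $\mu+j\alpha_i$, that is, $d_\mu(\alpha_i,j)$ times. The same count for $s_i\mu$ gives the numerator. This proves (12) and (R3). In particular $N$ is generically invertible, so part 1 and (R2) follow.

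For part 3, we have $\deg_\lambda N(\lambda)u_j\le k_j$ by construction. Differentiating (10) and (11) at $q=1$ gives
$$\sum_jk_j=\sum_{\alpha>0}\sum_{k\ge1}\operatorname{mult}\alpha\cdot\dim L[\mu+k\alpha]=\deg\det N_\mu.$$
So each of these inequalities is an equality, and (11) gives part 3. ∎

## 6. Proof of Theorem D

This section is independent of the preceding ones. We obtain the $\sigma_i$ by specializing the quantum dynamical Weyl group at a point that depends on the weight. It suffices to treat complex $q$, since a transcendental value covers the case of an indeterminate.

Put $q_i=q^{(\alpha_i,\alpha_i)/2}$ and $[z]_i=(q_i^z-q_i^{-z})/(q_i-q_i^{-1})$, with $[z]_i=z$ if $q=1$. We use the following result of Etingof and Varchenko [EV, §§3–4]. On an $\alpha_i$-string of highest weight $n$, with $m=n-2k$ and $z=(\lambda+\rho)(h_i)$, define
$$B_i(\lambda)f_i^{(k)}v=(-1)^kq_i^m\prod_{j=1}^k\frac{[z+j]_i}{[z-m-j]_i}\;f_i^{(n-k)}v.$$
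Then for a reduced word $w=s_{i_1}\cdots s_{i_l}$, the product
$$B_{i_1}(s_{i_2}\cdots s_{i_l}\cdot\lambda)\cdots B_{i_{l-1}}(s_{i_l}\cdot\lambda)\,B_{i_l}(\lambda)\tag{13}$$
depends only on $w$.

Substitute $z=m/2+\epsilon$. The coefficient becomes
$$q_i^m\prod_{j=1}^k\frac{[m/2+j+\epsilon]_i}{[m/2+j-\epsilon]_i}.$$
Every factor in the product is regular at $\epsilon=0$. Its value there is $1$, unless $j=-m/2$, when it is $-1$. Since $k\ge-m$, this exception occurs exactly when $m$ is negative and even.

So the value at $\epsilon=0$ is a scalar $c(m,q_i)=\pm q_i^m$ that does not depend on the string. In other words, $B_i(\lambda)|_{V[\mu]}$ is regular at $\lambda_\mu=\mu/2-\rho$, and
$$B_i(\lambda_\mu)|_{V[\mu]}=c(\mu(h_i),q_i)\,\sigma_i|_{V[\mu]}.$$

Now $w\cdot\lambda_\mu=\lambda_{w\mu}$ for every $w$. We may therefore evaluate (13) on $V[\mu]$ at $\lambda_\mu$ factor by factor. The roots $s_{i_l}\cdots s_{i_{j+1}}\alpha_{i_j}$ run through the inversions of $w$, so the result is
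$$\prod_{\gamma>0,\ w\gamma<0}c\big(\mu(\gamma^\vee),q^{(\gamma,\gamma)/2}\big)\cdot\sigma_{i_1}\cdots\sigma_{i_l}|_{V[\mu]}.$$
The scalar is nonzero and depends only on $w$ and $\mu$. Hence $\sigma_{i_1}\cdots\sigma_{i_l}$ is independent of the reduced word. Together with $\sigma_i^2=1$, this proves the theorem. ∎
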